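\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\R}{\mathbb R}
\newcommand{\KK}{\mathbb K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sH}{\mathsf H}
\newcommand{\sg}{\mathsf g}
\newcommand{\cc}{\mathsf c}
\newcommand{\dd}{\mathsf d}
\newcommand{\Ac}{A_{\rm c}}
\newcommand{\Bc}{B_{\rm c}}
\newcommand{\kF}{k_{\rm F}}
\newcommand{\lo}{{\rm long}}
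\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{The Linear Term in the Correlation Energy of Large Atoms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Numerical data suggest that the correlation energy of a neutral atom with $Z$ electrons has an expansion $-\Ac Z\log Z+\Bc Z+o(Z)$, with a coefficient $\Bc$ that the local density approximation fails to predict. We prove this expansion and give a formula for $\Bc$. Its nonlocal part is the random-phase energy of the classical Vlasov response of the Thomas--Fermi atom. The proof treats collective particle--hole pairs over the Hartree--Fock minimizer as approximate bosons and yields matching upper and lower bounds.
\end{abstract}

\tableofcontents

\section{Introduction}
Hartree--Fock theory gives the energy of a large atom with high accuracy. The part that it misses, the \emph{correlation energy}, is what density functionals have to model, and large atoms are a standard test for them. In this paper we compute the correlation energy up to an error that vanishes per electron.

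We use atomic units and consider
\[
H_Z:=\sum_{i=1}^Z\Big(-\frac12\Delta_{x_i}-\frac Z{|x_i|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}
\qquad\text{on }\textstyle\bigwedge^ZL^2(\R^3;\mathbb C^2)\,.
\]
Let $E_Z$ be the bottom of its spectrum, and let $E_Z^{\rm HF}$ be the minimum of the energy over all Slater determinants.

The leading order $Z^{7/3}$ of $E_Z$ is given by Thomas--Fermi theory \cite{LS77a}. It is followed by the Scott term $Z^2$ \cite{Hug90,SW87} and the Dirac--Schwinger term $Z^{5/3}$ \cite{FS94}. Bach \cite{Bac92} and Graf and Solovej \cite{GS94} proved that $0\le E_Z^{\rm HF}-E_Z\le CZ^{5/3-c}$ for some $c>0$. The published rigorous bounds that we know are all of this form.

Much more is expected. Kunz and Rueedi \cite{KR10} used a formal semiclassical version of the \emph{random-phase approximation (RPA)} to find terms of order $Z\log Z$ and $Z$. Burke, Cancio, Gould and Pittalis \cite{BCGP16} fitted atomic data to $-\Ac Z\log Z+\Bc Z$. Their $\Ac$ is the one predicted by the homogeneous gas \cite{GB57}. For $\Bc$ they found about $0.037$, whereas the local density approximation gives $-0.0045$. They conjectured that $\Bc$ is a functional of the Thomas--Fermi density. Its calculation is listed as an open problem in \cite[Section 5.3]{Cri23}. The two coefficients are of a different nature. Second order perturbation theory accounts for the logarithm, while charge fluctuations on the scale of the whole atom contribute to the linear term at every order.

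To sum these contributions we use the idea of Benedikter, Nam, Porta, Schlein and Seiringer \cite{BNPSS20}, which goes back to \cite{SBFB57}. A particle--hole pair that is spread over many fermionic modes hardly feels the Pauli principle. A moderate number of such pairs can therefore be treated by bosonic Bogoliubov theory. In \cite{BNPSS20} this gave an upper bound for a mean-field gas on the torus. Lower bounds and singular interactions were treated in \cite{BNPSS21,BPSS23,CHN23,CHN24}, and an upper bound for smooth interactions in infinite volume was proven in \cite{BLPS26}. All these works rely on plane waves. In an atom the reference state is not explicit, the mean-field potential has limited regularity, and the Fermi level could be highly degenerate. We construct the collective modes from the spectral projections of the Hartree--Fock operator, and we exclude degeneracy through the aperiodicity of the Thomas--Fermi flow \cite{FS93}.

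Several other ideas are borrowed. Completing a square with cubic operators is due to Christiansen, Hainzl and Nam \cite{CHN24}. A first order trial state was used in \cite{HPR20}. The decomposition of the Coulomb potential is a smooth version of that in \cite{FdL86}, and the inequality \eqref{eq:Gamma} is of the kind used in \cite{Bac92,GS94}. Our one-particle estimates use Solovej's potential bound \cite{Sol03}, Morawetz multipliers \cite{Mor68,PV99}, and the argument of Duistermaat and Guillemin \cite{DG75}.

\section{Main Result}
Let $U$ be the Thomas--Fermi potential of the neutral atom of unit charge. Put $\kF:=\sqrt{2U}$ and $\rho^{\rm TF}:=\kF^3/(3\pi^2)$, so that $\int\rho^{\rm TF}=1$. Consider the classical Hamiltonian $p(y,\xi):=|\xi|^2/2-U(y)$ and the Liouville measure $d\Sigma:=2(2\pi)^{-3}\delta(p)\,dy\,d\xi$. The flow $\Phi_t$ of $p$ is defined almost everywhere, and $\cL:=-i\{p,\cdot\}$ is its self-adjoint generator on $L^2(\Sigma)$. For $u>0$ and functions $F$ of $y$, define
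\[
\langle F,\chi_u^{\rm cl}F\rangle:=\Big\langle F,\frac{\cL^2}{\cL^2+u^2}F\Big\rangle_{L^2(\Sigma)},\qquad
Y_u:=4\pi(-\Delta)^{-1/2}\chi_u^{\rm cl}(-\Delta)^{-1/2}\,.
\]
Thus $\chi_u^{\rm cl}$ is the Vlasov response of the Thomas--Fermi atom at frequency $iu$. With $\lambda:=\xi\cdot q+|q|^2/2$, set
\[
g_{\rm cl}(u):=\frac{\tr[Y_u-\log(1+Y_u)]}{2\pi}\,,\qquad
g_{\rm hom}(s):=\frac32\int_{\R^3}\frac{dq}{|q|^4}\Big(\frac1{2\pi^3}\int_{|\xi|<1<|\xi+q|}\frac{\lambda\,d\xi}{\lambda^2+s^2}\Big)^2 .
\]
Finally, let $e_{\rm x}:=\frac{\log2}6-\frac{3\zeta(3)}{4\pi^2}$. This is the second order exchange energy per particle of the homogeneous electron gas, at any density \cite{OMS66}.

\begin{thm}[Correlation Energy to Order $Z$]\label{thm:main}
As $Z\to\infty$,
\[
E_Z=E_Z^{\rm HF}-\Ac Z\log Z+\Bc Z+o(Z)\,,
\]
where $\Ac=2(1-\log2)/(3\pi^2)$ and
\begin{equation}\label{eq:B}
\begin{split}
\Bc={}&\int_0^\infty\Big(\frac{3\Ac}u1_{u>1}-g_{\rm cl}(u)\Big)du+\int_0^\infty\Big(\frac{3\Ac}s1_{s<1}-g_{\rm hom}(s)\Big)ds\\
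&-6\Ac\int_{\R^3}\rho^{\rm TF}\log\kF+e_{\rm x}\,.
\end{split}
\end{equation}
The operators $Y_u$ are Hilbert--Schmidt, and the integrals converge absolutely.
\end{thm}

\begin{rems}\
\begin{enumerate}
\item The constant $\Bc$ is determined by Thomas--Fermi theory, in agreement with the conjecture in \cite{BCGP16}. In particular, shell effects in $E_Z-E_Z^{\rm HF}$ are $o(Z)$. No closed shell condition is needed.
\item The first integral in \eqref{eq:B} depends on whole classical orbits and contains all powers of the interaction. The other three terms are local.
\item On the way we prove that the RPA built on the Hartree--Fock operator, supplemented by second order exchange, is accurate up to $O(Z^{1-c})$; see Theorem \ref{thm:rpa}.
\item We have not evaluated \eqref{eq:B} numerically. For a comparison with data, note that our reference is the unrestricted Hartree--Fock energy.
\end{enumerate}
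\end{rems}

Sections \ref{sec:pairs} to \ref{sec:trial} reduce the problem to a one-particle expression, which is evaluated in Section \ref{sec:eval}. The one-particle bounds are proven in Section \ref{sec:count}.

We write $a\lesssim b$ for $a\le Cb$ and $a\prec b$ for $a\le C(\log Z)^Cb$. The constants $c,C>0$ do not depend on $Z$, which is assumed large. For operators, $\|\cdot\|$ is the operator norm and $\|\cdot\|_p$ is the Schatten norm.

\section{Collective Pairs in an Atom}\label{sec:pairs}
\subsection{Expansion around the Hartree--Fock Minimizer}
Let $\Omega$ be a Hartree--Fock minimizer \cite{LS77b}, with one-particle projection $P$ and density $\rho$. Put $Q:=1-P$, $H_0:=-\Delta/2$ and $\varphi:=Z/|x|-\rho*|x|^{-1}$. Let $X$ be the operator with kernel $P(x,y)/|x-y|$. The range of $P$ is spanned by eigenfunctions for the $Z$ lowest eigenvalues of $H_0-\varphi-X$. Let $\mu\le0$ be the highest of these, and set
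\[
h:=H_0-\varphi-X-\mu\,,\qquad \Pi_E:=1(|h|\le E)\,.
\]

Fix a smooth radial function $f_0$ with $1_{B(0,1/2)}\le f_0\le1_{B(0,1)}$. A \emph{bump} is a function $f=f_0((\cdot-z)/r)$, and we write $B_f:=B(z,r)$. By scaling, a suitable multiple $d\nu$ of $r^{-5}dz\,dr$ satisfies $\int f(x)f(y)\,d\nu=|x-y|^{-1}$. With $n(A):=\dG(A)-\tr AP$ and $F_f:=QfP$, this gives
\begin{equation}\label{eq:H}
H_Z-E_Z^{\rm HF}=\KK+\frac12\int W_f\,d\nu\,,\qquad W_f:=n(f)^2-n\big(f(Q-P)f\big)-\|F_f\|_2^2\,,
\end{equation}
where $\KK:=n(h)$. The integral converges absolutely on the form domain of $H_Z$.

Let $\cc_i$ annihilate an excitation. It removes an electron from a mode in $\operatorname{Ran}Q$ (a particle), or adds one to a mode in $\operatorname{Ran}P$ (a hole). Then $\Omega$ is the vacuum, $\KK$ is the second quantization of $e:=|h|$, and $W_f$ is the Wick ordered square of $n(f)$. For a unit vector $\Psi$ with one-particle density matrix $\gamma$, we have
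\begin{equation}\label{eq:Gamma}
\Gamma:=Q\gamma Q+P(1-\gamma)P\ge(\gamma-P)^2\,,\qquad K:=\langle\Psi,\KK\Psi\rangle=\tr|h|\Gamma\,.
\end{equation}

The \emph{pair space} $\cH$ consists of the Hilbert--Schmidt operators $G=QGP$. The pair energy is $\Lambda G:=[h,G]$; it is non-negative. We put $b^*(G):=\dG(G)$. Let $\cN_\tau$ count the excitations of energy above $\tau$. If $G$ and $G'$ involve only such modes, the anticommutation relations give $\|b(G)\Phi\|\le\|G\|_2\|\cN_\tau^{1/2}\Phi\|$ and
\begin{equation}\label{eq:ccr}
\big\|\big([b(G),b^*(G')]-\langle G,G'\rangle\big)\Phi\big\|\le\|G\|\,\|G'\|\,\|\cN_\tau\Phi\|\,.
\end{equation}
So a pair is almost bosonic if $\|G\|\ll\|G\|_2$. We will also use that $\|\dG(A)^*\Phi\|^2\le\|\dG(A)\Phi\|^2+\|A\|_2^2\|\Phi\|^2$ for every $A$.

\subsection{One-Particle Bounds}
Let $L:=Z^{-1/3}$ and $R_*:=Z^{-1/6}$. The local momentum, density of states and energy resolution are measured by
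\[
k(x):=1+\min\{Z,(Z/|x|)^{1/2},|x|^{-2}\}\,,\qquad D:=k+Z^{-2/3}k^2\,,\qquad E_*:=\min\{Z,k/L\}\,.
\]
On $|x|\le4R_*$ we have $D\lesssim\min\{Z^{1/3}/|x|,|x|^{-2}\}$, and the integrals of $D^2$ and $Dk$ over this ball are $O(Z^{1/3})$. For a bump with $r\le L$, let $k_f$ and $D_f$ be the values of $k$ and $D$ at radius $|z|+r$. They are comparable to the averages over $B(z,2r)$. Put $\vartheta_f:=\min\{1,k_fr\}$ and $E_f:=k_f\vartheta_f/r$. Let $\rho_E$ and $\rho_E^-$ be the densities of $\Pi_E$ and $P\Pi_E$.

The next two propositions are proven in Section \ref{sec:count}.

\begin{prp}[Local Spectral Bounds]\label{prp:local}
Let $f$ be a bump with $r\le L$ and $|z|\le2R_*$.
\begin{itemize}
\item[(a)] We have $|\mu|\lesssim1$, $\rho\lesssim k^3$, $\rho_E\lesssim k^3+E^{3/2}$ and $\int_{|x|\ge R_*/2}\rho\lesssim Z^{1/2}$. The density of $X^2$ is $O(k^5)$. As operators, $0\le X\lesssim k$ and $H_0+k^2\lesssim Z^{1/3}(|h|+Z)$.
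\item[(b)] If $|x|\le4R_*$ and $E\ge E_*(x)$, then $\rho_E(x)\lesssim D(x)E+E^{3/2}$ and $\rho_E^-(x)\lesssim D(x)E$.
\item[(c)] If $\min\{Z,k_f/L\}\le E\lesssim k_f^2$, then $\|1_{B_f}\Pi_E\|^2\lesssim r\vartheta_f^2D_fE/k_f^2$.
\item[(d)] We have $\|F_f\|_2^2\lesssim r^3D_fE_f$. If $k_fr\ge1$ and $E\ge E_f$, then $\|1(\Lambda>E)F_f\|_2^2\lesssim r^3D_fE_f^2/E$. Both bounds hold for every function supported in $B_f$ with $|\partial^\alpha f|\lesssim r^{-|\alpha|}$ for $|\alpha|\le2$.
\end{itemize}
\end{prp}

\begin{prp}[No Degeneracy at the Fermi Level]\label{prp:nondeg}
There is a small $d>0$ such that, for $Z^{1-d}\le E\le Z$ and every ball $B$ of radius $LZ^{-2d}$ centered in $|x|\le LZ^d$,
\[
\int_B\rho_E\lesssim E\int_BD\,.
\]
\end{prp}

We record three consequences, for $Z^{1-d}\le E\le Z$. First,
\begin{equation}\label{eq:count}
\int_{|x|\le R}\rho_E\lesssim RE\qquad\text{for }L\le R\le LZ^d\,.
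\end{equation}
Second, for $\varrho=\rho_E1_{|x|\le LZ^d}$ and for $\varrho=\rho_E^-$,
\begin{equation}\label{eq:riesz}
\iint_{|x-y|\le R}\frac{\varrho(x)\varrho(y)}{|x-y|^2}\lesssim E^2\log(2R/L)\qquad\text{for }R\ge L\,.
\end{equation}
To see this in $|x|\le R_*$, use $\varrho\lesssim DZ$ for $|x-y|\le10LZ^{-2d}$. At larger distances replace $\varrho$ by $ED$, using Proposition \ref{prp:nondeg}, or Proposition \ref{prp:local}(b) if $|x|>LZ^d$. The region $|x|\ge R_*/2$ is covered by the Hardy--Littlewood--Sobolev inequality, since the $L^{3/2}$ norm of $\rho$ there is $O(Z^{2/3})$.

Third, since there are as many particles as holes,
\begin{equation}\label{eq:trGamma}
\tr\Gamma\le2\tr P\Pi_{Z^{2/3}}+2Z^{-2/3}K\lesssim Z^{2/3-d/2}+Z^{-2/3}K\,.
\end{equation}
Here we used \eqref{eq:count} with $R=LZ^{d/2}$, and Proposition \ref{prp:local}(a),(b) outside this radius.

\subsection{The Effective Energy}
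Define $J:L^2(\nu)\to\cH$ by $J\zeta:=\int\zeta(f)F_f\,d\nu$. We write $J_\cS$ if the integral is restricted to a set $\cS$ of bumps. We write $J^\tau$ if $F_f$ is replaced by $F_f^\tau:=(1-\Pi_\tau)F_f(1-\Pi_\tau)$. To any such family of vectors we associate an integral operator on $L^2(\nu)$ and two tensors,
\[
\chi_\omega(f,f'):=2\Re\langle F_f,(\Lambda-i\omega)^{-1}F_{f'}\rangle\,,\qquad w:=\int F_f\otimes F_f\,d\nu\,,\qquad t:=(\Lambda\otimes1+1\otimes\Lambda)^{-1}w\,.
\]
Each tensor has two particle and two hole indices. Let $\mathcal X$ exchange the hole indices. With the regularized determinant $\det_2(1+A)=\det((1+A)e^{-A})$, put
\[
\cE(J):=\frac1{4\pi}\int_\R\log{\det}_2(1+\chi_\omega)\,d\omega\,,\qquad \cE_2(J):=\tfrac12\langle w,t\rangle\,,\qquad \cE_{\rm x}(J):=\tfrac12\langle w,\mathcal Xt\rangle\,.
\]
The residue theorem gives $\cE_2=(8\pi)^{-1}\int_\R\tr\chi_\omega^2\,d\omega$, so $-\cE_2$ is the second order part of $\cE$. The natural norms are
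\[
\|J\|_\omega:=\|(\Lambda+|\omega|)^{-1/2}J\|_4\,,\qquad \tn J^4:=\int_0^\infty\|J\|_\omega^4\,d\omega\,.
\]
Indeed, $\|\chi_\omega\|_2\lesssim\|J\|_\omega^2$. The operator $\chi_\omega$ is real and $\chi_\omega+\chi_\omega^*\ge0$, so $\|(1+\chi_\omega)^{-1}\|\le1$. Differentiating along a segment, we get
\begin{equation}\label{eq:lip}
|\cE(J)-\cE(J')|\lesssim\tn{J-J'}\,(\tn J+\tn{J'})^3\,.
\end{equation}
The same bound holds for $\cE_2$ and $\cE_{\rm x}$, because $t=\int_0^\infty(e^{-s\Lambda}\otimes e^{-s\Lambda})w\,ds$ and $e^{-s\Lambda}\le(1+s\Lambda)^{-1}$.

We now fix $\beta>0$ sufficiently small depending on $d$, and then $\varepsilon>0$ sufficiently small depending on $\beta$. Set
\[
r_1:=LZ^{-\beta}\,,\qquad M:=Z^\varepsilon\,,\qquad \delta:=Z/M^2\,.
\]
A bump is called \emph{long} if $r\ge r_1$ and \emph{short} otherwise. In expressions such as $Z^{C\beta}$ and $M^C$, the constant $C$ is absolute.

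\begin{thm}[Validity of the RPA]\label{thm:rpa}
There is $c>0$ such that
\[
E_Z-E_Z^{\rm HF}=\cE(J^\delta)+\cE_{\rm x}(J^\delta)+O(Z^{1-c})\,.
\]
\end{thm}

The rest of this section prepares the proof. Let $\mathfrak m(\omega):=(Z/\omega)^{1/2}\min\{1,Z^{4/3}/\omega\}^{1/16}$. Let $\cS_T(\omega)$ be the set of bumps for which both $(|z|+r)/L$ and $r\omega/Z^{2/3}$ lie in $[1/T,T]$.

\begin{lem}[Size of the Coupling]\label{lem:J}
Let $1\le T\le Z^{1/6}$ and $Z^{1-d}\le\tau\le\delta$.
\begin{itemize}
\item[(a)] We have $\|J_\lo\|^2\prec Z^{1+\beta/2}$ and $\|J_\lo\|_2^2\lesssim Z^{1+2\beta}$. The bumps with $|z|+r\ge TL$ contribute $O(Z^{1+2\beta}/T)$ to the latter.
\item[(b)] Let $\omega\ge Z$. Then $\|J\|_\omega^2\lesssim\mathfrak m(\omega)$ and $\|J-J^\delta\|_\omega^2\prec M^{-1/16}\mathfrak m(\omega)$. If $\cS$ is disjoint from $\cS_T(\omega)$, then $\|J_\cS\|_\omega^2\lesssim T^{-1/16}\mathfrak m(\omega)$.
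\item[(c)] For $0<\omega\le Z$ we have $\|J^\tau\|_\omega^2\lesssim\log^2(2Z/\omega)$. Hence $\tn{J^\tau}^4\lesssim Z\log Z$. Replacing $\tau$ by $\delta$, or discarding bumps with $|z|+r\ge ML$, changes $J^\tau$ by $O(Z^{1/4-c})$ in this norm.
\end{itemize}
\end{lem}
\begin{proof}
For real $F$ we have $2\|QFP\|_2^2=\iint|P(x,y)|^2(F(x)-F(y))^2$. Put $s_r(x):=\int|P(x,y)|^2\min\{1,|x-y|^2/r^2\}\,dy$. Averaging the identity over bumps $f'$ of radius $r$ gives
\begin{equation}\label{eq:sr}
\int_{B(z,r)}s_r\lesssim r^{-3}\int_{|z'-z|\le2r}\|F_{f'}\|_2^2\,dz'\,.
\end{equation}
By Proposition \ref{prp:local}(a),(d), it follows that $\int_{|x|\ge R}s_L\lesssim Z^{2/3}\min\{1,L/R\}+Z^{1/2}$. If $r\ge L$, then $\|F_f\|_2^2\lesssim\int_{B_f}s_L$. So the bumps with $r\ge L$ and $|z|+r\ge TL$ contribute $O(Z/T)$ to $\|J\|_2^2$, and those with $r\ge R\ge L$ contribute $O(ZL/R)$.

For the bumps with $r\le L$ and $|z|\ge R_*$ we use $\|QFP\|_2^2\le\int\rho|F|^2$. They contribute $O(Z^{1/2}/r_1)$ to $\|J_\lo\|_2^2$ and $O(Z^{2/3}/\omega)$ to $\|J\|_\omega^2$. Note that $\|J\|_\omega^2$ is subadditive in the set of bumps.

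Divide the remaining bumps into cells $\mathcal C$ on which $r$ and $R=|z|+r$ vary by at most a factor two. For $F=\int_{\mathcal C}\zeta f\,d\nu$, Cauchy--Schwarz gives $|F(x)|^2\lesssim a(x)$ and
\[
|F(x)-F(y)|^2\lesssim(a(x)+a(y))\min\{1,|x-y|^2/r^2\}\,,\qquad a:=r^{-1}\int_{\mathcal C}|\zeta|^21_{B_f}\,d\nu\,.
\]
By \eqref{eq:sr} and Proposition \ref{prp:local}, we get $\|J_{\mathcal C}\|^2\lesssim r^2D_fE_f$ and $\|FP\Pi_E\|_2^2\lesssim r^2D_fE\|\zeta\|^2$ for $E\ge Z$. The first bound and Proposition \ref{prp:local}(d) complete the proof of (a).

Let $\omega\ge Z$ and $Y:=(\Lambda+\omega)^{-1/2}J_{\mathcal C}$. Summing over dyadic hole energies between $\omega$ and $E_f$ gives $\|Y\|^2\lesssim r^2D_f\log(1+E_f/\omega)$. In the same way, $\|Y\|_2^2\lesssim R^3r^{-1}D_f\log(1+E_f/\omega)$. With $\hat R=R/L$ and $\hat r=r\omega/Z^{2/3}$, therefore,
\[
\|J_{\mathcal C}\|_\omega^2\le\|Y\|\,\|Y\|_2\lesssim\mathfrak m(\omega)\min\{\hat R,1/\hat R\}^{1/16}\min\{\hat r,1/\hat r\}^{1/4}\,.
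\]
Here we used $E_f\le\min\{k_f/r,k_f^2\}$, and $\log(1+x)\lesssim x^\theta\min\{1,x\}^{1/16}$ for $\theta=\frac14,\frac34$. Summation gives the first and last claims in (b). For the bumps with $|z|+r\le ML$, the square of the norm of $(J-J^\delta)\zeta$ is at most $2\int\rho_\delta|F|^2$. By \eqref{eq:riesz} they contribute $\prec\delta/\omega$ to $\|J-J^\delta\|_\omega^2$, for every $\omega>0$. This proves (b).

In (c), the bumps with $r\ge LZ/\omega$ contribute $O(1)$ by the first paragraph. For the others, bound $(\Lambda+\omega)^{-1}$ by a multiple of $(\Lambda+Z)^{-1}+\sum_EE^{-1}1(\text{hole energy}\le E)$, with $E$ dyadic between $\max\{\omega,\tau\}$ and $Z$. Then apply \eqref{eq:riesz}. For the last claim, use this logarithmic bound when $\omega\le ZM^{-1/32}$. For larger $\omega$ use (b), together with $\|\cdot\|_\omega^2\le(Z/\omega)\|\cdot\|_Z^2$ for $\omega\le Z$.
\end{proof}

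A splitting of the four indices of $t$ into two non-empty groups turns $t$ into an operator. We call the splitting \emph{mixed} if it separates some particle from the hole of the same pair. For $G\in\cH$, let $t\bar G\in\cH$ be the contraction of one pair of $t$ with $G$.

\begin{lem}[The Second Order Amplitude]\label{lem:t}
Let $t$ be associated with $J_\cS^\delta$. For every mixed splitting, $t$ has norm $\prec M^2Z^{-1/3}$. If $e^{1/2}$ is applied to one index, the norm is $\prec MZ^{1/6}$. Moreover, $\|\Lambda^{-1/2}J^\delta\|\prec M$. If all bumps in $\cS$ are short, then
\begin{equation}\label{eq:tsmall}
\|\Lambda^{-1/2}J_\cS^\delta\|\prec MZ^{-\beta/2}\,,\quad \|t\|_2\prec M^2Z^{-\beta/2}\,,\quad \int_\lo\|t\bar F_f\|_2^2\,d\nu\prec M^4Z^{1-\beta/2}\,.
\end{equation}
\end{lem}
\begin{proof}
Let $\varrho$ be the density of $P(1-\Pi_\delta)|h|^{-1}$. Then $\varrho\prec M^2D$ on $|x|\le R_*$, and $\varrho\le\rho/\delta$ elsewhere. Hence, uniformly in $y$,
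\begin{equation}\label{eq:varrho}
\int\frac{\varrho(x)\,dx}{|x-y|}\prec M^2,\qquad \int_{|x-y|\le2r_1}\frac{\varrho(x)\,dx}{|x-y|}\prec M^2Z^{-\beta},\qquad \int\frac{\varrho(x)\,dx}{|x-y|^2}\prec M^2Z^{1/3},
\end{equation}
and $\int\varrho^2\prec M^4Z^{1/3}$. Let $v(x,y):=\int_\cS f(x)f(y)\,d\nu\le|x-y|^{-1}$. The squared singular values of $\Lambda^{-1/2}J_\cS^\delta$ are bounded by the eigenvalues of $\varrho^{1/2}v\varrho^{1/2}$. Schur's test gives the two operator norms. For short bumps, $\|t\|_2\le\|\Lambda^{-1/2}J_\cS^\delta\|_4^2\lesssim(r_1\int\varrho^2)^{1/2}$. The last bound in \eqref{eq:tsmall} then follows from Lemma \ref{lem:J}(a).

In a mixed splitting, $w$ acts as multiplication by $v(x,y)$ between projections. Use half of the damping in $(e^{-s\Lambda}\otimes e^{-s\Lambda})w$ on a hole index. The squared norm is then at most $\sup_y\int v(x,y)^2\varrho_s(x)\,dx$, where $\varrho_s\lesssim e^{-s\delta/2}\min\{\varrho/s,\rho\}$ is the density of $P(1-\Pi_\delta)e^{-s|h|}$. The other half absorbs a factor $e^{1/2}$ at the price $s^{-1/2}$. Integration over $s$ proves the first two claims.
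\end{proof}

Let $\cS$ be the set of all short bumps, or of those with $|z|\le ML$. Put $\cE_\cS:=\cE_2(J_\cS^\delta)-\cE_{\rm x}(J_\cS^\delta)$. We claim that, for $Z^{1-d}\le\tau\le\delta$,
\begin{equation}\label{eq:split}
\cE(J^\delta)+\cE_{\rm x}(J^\delta)=\cE(J_\lo^\tau)-\cE_\cS-\Re\int_\lo\langle F_f,t\bar F_f\rangle\,d\nu+O(Z^{1-c})\,.
\end{equation}
By \eqref{eq:lip} and Lemma \ref{lem:J}(c), it suffices to take all short bumps and $\tau=\delta$. The second order parts then agree exactly. The exchange terms involving a long bump are $\prec M^2Z^{-1/3}\|J_\lo\|_2^2$ by the mixed bound. Finally, the derivative of $\log\det_2(1+A)+\frac12\tr A^2$ is $\tr\dot AA^2(1+A)^{-1}$. So dropping the short bumps changes $\cE+\cE_2$ by at most $C\|\Lambda^{-1/2}J_\cS^\delta\|\,\|\Lambda^{-1/2}J^\delta\|\,\tn{J^\delta}^4$. This proves \eqref{eq:split}.

\subsection{Construction of the Collective Modes}
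Let $\cS_0$ be the set of long bumps with $|z|+r\le LZ^{10\beta}$, so that $\nu(\cS_0)\le Z^{1/3+C\beta}$. We take $\tau=Z^{1-20\beta}$ for the lower bound and $\tau=\delta$ for the upper bound. Let $e_0$ be the excitation energy $e$ rounded down to the mesh $\tau(1+Z^{-\beta})^j$, $j\ge0$, with $e_0=0$ where $e\le\tau$. Let $\Lambda_0$ be the corresponding pair energy. A \emph{block} is a subspace of $\cH$ on which the particle and the hole have fixed non-zero values of $e_0$. The blocks replace the patches of \cite{BNPSS20}.

\begin{lem}[Collective Modes]\label{lem:modes}
There are at most $Z^{C\beta}$ orthonormal vectors $G_\alpha\in\cH$, each lying in one block, such that
\[
\Lambda_0G_\alpha=\lambda_\alpha G_\alpha\,,\qquad\lambda_\alpha\le Z^{1+C\beta}\,,\qquad\|G_\alpha\|\le Z^{-1/3+C\beta}\,.
\]
The projection $\mathcal P$ onto their span $\cH_0$ satisfies $\|(1-\mathcal P)J_{\cS_0}^\tau\|_2^2\lesssim Z^{1-20\beta}$.
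\end{lem}
\begin{proof}
By Proposition \ref{prp:local}(d), with a partition of unity if $r>L$, we may discard the blocks with energy above $E=Z^{1+C\beta}$. There remain at most $Z^{C\beta}$ blocks. For $f,f'\in\cS_0$ we have $\|(f-f')P\Pi_{2E}\|_2\le Z^{1/3+C\beta}\sup|f-f'|$. Choose a fine net in $\cS_0$. It shows that the component of $J_{\cS_0}^\tau$ in each block is, up to the allowed error, of rank at most $Z^{C\beta}$.

In each block it therefore suffices to keep the singular vectors with singular value at least $s_0=Z^{1/2-C\beta}$. There are at most $\|J_\lo\|_2^2/s_0^2$ of them in total. Each is a function $s^{-1}\int\zeta f\,d\nu$ placed between two projections, with $s\ge s_0$ and $\|\zeta\|=1$. This function is bounded by $Cs_0^{-1}r_1^{-1/2}$.
\end{proof}

We write $\cE^0$ for the functional $\cE$ with $\Lambda_0$ in place of $\Lambda$. On the blocks, the two resolvents differ by a relative error $O(Z^{-\beta})$. Also, $\tn Y^4\lesssim\|Y\|_2^4/\tau$ if $Y$ maps into $\{\Lambda\ge\tau\}$. With Lemma \ref{lem:J}(c) we obtain
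\begin{equation}\label{eq:E0}
\cE^0(\mathcal PJ_{\cS_0})=\cE(J_\lo^\tau)+O(Z^{1-c})\,.
\end{equation}

\section{The Lower Bound}\label{sec:lower}
In this section $\Psi$ is a unit vector in the form domain of $H_Z$, and $\langle\cdot\rangle$ is its expectation.

\subsection{Removing the Non-Bosonic Terms}
A short bump is \emph{inner} if $|z|\le ML$, \emph{outer} if $ML<|z|\le R_*$, and \emph{far} otherwise. For inner bumps put $\delta_f:=\delta$. For outer bumps choose $\delta_f\in2^{\mathbb Z}\delta$ within a factor two of $k_f/L$. Abbreviate
\[
\Pi_0:=\Pi_{\delta_f}\,,\qquad\Pi_+:=Q(1-\Pi_0)\,,\qquad\Pi_-:=P(1-\Pi_0)\,,\qquad f_{ab}:=\Pi_af\Pi_b\,.
\]
Define $b_1:=\dG(f_{-+})$, $b_0:=\dG(f_{-0}+f_{0+})$ and $b:=b_0+b_1$. Let $n_f:=\tr1_{B_f}\Pi_0$ and $m_f:=\tr1_{B_f}(1-\Pi_0)\Gamma(1-\Pi_0)$.

\begin{lem}[Correlation Inequality]\label{lem:corr}
For inner and outer bumps,
\[
\langle W_f\rangle\ge2\Re\langle bb\rangle-2\|b\Psi\|^2-C\vartheta_f^{3/2}m_f-C\vartheta_f^{1/2}(r/L)\,n_f\,.
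\]
\end{lem}
\begin{proof}
Write $b=\dG(G)$ and $\mathcal D:=n(f_{--}+f_{00}+f_{++})$. Then $n(f)=b+b^*+\mathcal D$, and
\[
n(f)^2=(\mathcal D+2b)^*(\mathcal D+2b)+bb+b^*b^*-2b^*b+\dG(Y)\,,\qquad Y:=[G-G^*,f]-[G,G^*]\,.
\]
Multiplying out the blocks gives
\[
Y-f(Q-P)f=f_{--}^2-f_{++}^2+\sum_{a,a'}f_{a0}S_{aa'}f_{0a'}\,,\qquad\|S_{aa'}\|\le2\,.
\]
Since $b\Omega=0$ and $W_f$ has zero expectation in $\Omega$, the remaining constant is $-\|\mathcal D\Omega\|^2\ge-\|f_{00}\|_2^2$.

By Proposition \ref{prp:local}(c), $\eta:=\|1_{B_f}\Pi_0\|^2\lesssim\vartheta_f^2r/L$. The constant and the term $a=a'=0$ are $O(\eta n_f)$. If $a'\ne0$, then \eqref{eq:Gamma} gives
\[
|\tr f_{a0}S_{aa'}f_{0a'}(\gamma-P)|\le2(n_f\eta m_f)^{1/2}\le\vartheta_f^{3/2}m_f+\vartheta_f^{-3/2}\eta n_f\,.
\]
The case $a\neq0$ is symmetric. It remains to bound $\|(\mathcal D+2b)\Psi\|^2-\tr(f_{++}^2+f_{--}^2)\Gamma$ from below. This quantity is at least $-m_f$, which suffices if $k_fr\ge1$.

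If $k_fr<1$, then $q:=\tr1_{B_f}(\Pi_-+\Pi_0)\lesssim\vartheta_f^3$, so $\tr f_{--}^2\Gamma\le qm_f$. Write $\mathcal D+2b=\mathcal D_++\mathcal D'+2b'$, with $\mathcal D_+:=\dG(f_{++})$ and $b':=\dG(f_{-+}+f_{0+})$. The operator $\mathcal D'$ has norm $O(q)$ and commutes with $\mathcal D_+\ge0$. Hence $|\langle\mathcal D_+\mathcal D'\rangle|\lesssim qm_f$. Let $a_x$ be the field operator projected by $\Pi_+$. Then
\[
I:=\langle\mathcal D_+^2\rangle-\tr f_{++}^2\Gamma=\iint f(x)f(y)\|a_xa_y\Psi\|^2\ge0\,,
\]
and Cauchy--Schwarz gives $|\langle\mathcal D_+b'\rangle|\le(qm_fI)^{1/2}$. Expanding the square, we obtain the lower bound $-Cqm_f$.
\end{proof}

Next we bound the pair operators by the kinetic energy. Let $\Delta_j:=1(2^{j-1}\delta<|h|\le2^j\delta)$ for $j\in\mathbb Z$, and put $\kappa_f:=\sum_j2^j\delta\,\tr1_{B_f}\Delta_j\Gamma\Delta_j$. On each dyadic range of radii, $\int r\kappa_f\,d\nu\lesssim K$. We claim that
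\begin{equation}\label{eq:pair}
\|b_0\Psi\|^2+\|b_1\Psi\|^2\prec M_f^2\,r^3D_f\kappa_f\,,
\end{equation}
where $M_f=M$ for inner bumps and $M_f=1$ for outer bumps. Let $A,A'$ be mutually orthogonal spectral projections with $A'\le Q$. Writing $\dG(AfA')$ as an integral of field operators gives
\[
\|\dG(AfA')\Psi\|^2\le\tr(1_{B_f}A)\,\tr(1_{B_f}A'\Gamma A')\,.
\]
If $A\le P$, the same holds with $A$ and $A'$ exchanged on the right. Decompose the transitions dyadically and attach $\Gamma$ to the side of higher excitation energy, except that a particle of energy above $k_f^2$ always carries $\Gamma$. Bound the other trace by Proposition \ref{prp:local}(a),(b). There are $O(\log Z)$ terms, apart from those with particles above $k_f^2$, which sum geometrically. This proves \eqref{eq:pair}.

\begin{prp}[Reduction to a Pair Hamiltonian]\label{prp:red}
Let
\[
\mathcal V:=\frac12\int_{\rm inner}\big(b^*(F_f^\delta)^2+b(F_f^\delta)^2\big)\,d\nu+\frac12\int_\lo\big(n(f)^2-\|F_f\|_2^2\big)\,d\nu\,.
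\]
Then $\langle H_Z\rangle-E_Z^{\rm HF}\ge K+\langle\mathcal V\rangle-Z^{-c}(K+Z)$.
\end{prp}
\begin{proof}
\emph{Inner and outer bumps.} We have $\int\vartheta_f^{3/2}1_{B_f}(x)\,d\nu\lesssim k(x)$. For inner bumps we use $k\lesssim Z^{-1/3}(|h|+Z)$, which follows from Proposition \ref{prp:local}(a). For outer bumps we use $m_f\lesssim\kappa_f/\delta_f$. Thus $\int\vartheta_f^{3/2}m_f\,d\nu\lesssim M^2Z^{-1/3}K$. By \eqref{eq:count} and Proposition \ref{prp:local}(b),
\[
\int\vartheta_f^{1/2}(r/L)\,n_f\,d\nu\prec M\delta+L^{-2}\int_{ML\le|z|\le R_*}k^2\lesssim Z/M\,.
\]
Put $\mathfrak b:=\|b_0\Psi\|+\|b_1\Psi\|$. Since $b_0$ and $b_1$ commute, $|\langle bb-b_1b_1\rangle|\lesssim\mathfrak b^2+\mathfrak b\,n_f^{1/2}$. For outer bumps we also use $|\langle b_1b_1\rangle|\le\mathfrak b^2+\mathfrak b\|F_f\|_2$. We have $r^2D_f\lesssim r/L$, and on each dyadic range of radii,
\[
\int r^2D_fn_f\,d\nu\lesssim Zr/L\,,\qquad\int_{\rm outer}r^2D_f\|F_f\|_2^2\,d\nu\lesssim ZM^{-3}\min\{1,Zr\}\,.
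\]
By \eqref{eq:pair} and Cauchy--Schwarz, the total of these errors is
\[
\prec M^2Z^{-\beta}K+(MZ^{-\beta/2}+M^{-3/2})(KZ)^{1/2}\,.
\]

\emph{Far bumps.} Let $q:=\tr fP$. Using either $n(f)^2\ge0$ or $\dG(f)^2\ge\dG(f^2)$, we get $W_f\ge-2\min\{1,q\}(\dG(f)+q)$. Also $\langle\dG(f)\rangle\le2q+2\tr f\Gamma$. So the integral is at least $-CZ^{1/3}(Z^{1/2}+\tr\Gamma)$.

\emph{Long bumps.} The off-diagonal part of $f(Q-P)f$ contains a factor $F_f$. By \eqref{eq:Gamma},
\[
\int_\lo|\langle n(f(Q-P)f)\rangle|\,d\nu\lesssim r_1^{-1}\tr\Gamma+\|J_\lo\|_2\,(r_1^{-1}\tr\Gamma)^{1/2}\,.
\]
The last two errors are admissible by \eqref{eq:trGamma}.
\end{proof}

\subsection{Completing the Square at Short Range}
Let $\cS$ be a set of short bumps, and let $t$ be associated with $J_\cS^\delta$. Define
\[
\cT:=\frac12\int_0^\infty ds\int_\cS b^*(e^{-s\Lambda}F_f^\delta)^2\,d\nu\,,\qquad\dd_i^*:=[\cc_i,\cT]\,,\qquad\xi(\Psi):=\big((\cc_i+\dd_i^*)\Psi\big)_i\,.
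\]
One-particle operators act on the index $i$ of $\xi(\Psi)$.

\begin{lem}[Short-Range Square]\label{lem:square}
We have
\[
K+\Re\int_\cS\langle b(F_f^\delta)^2\rangle\,d\nu=\|e^{1/2}\xi(\Psi)\|^2-\cE_\cS+\mathcal Q-\mathcal R\,,
\]
where $0\le\mathcal Q\prec M^2Z^{1/3}\langle\cN_\delta^3\rangle$ and $\mathcal R\ge0$. If $\cS$ is the set of inner bumps, then $\mathcal R\prec M^4Z^{-2\beta}K$.
\end{lem}
\begin{proof}
Write $\cT=\sum\hat t_{ijkl}\cc_i^*\cc_j^*\cc_k^*\cc_l^*$, where $\hat t$ is the antisymmetrization of $t/2$. Let $g$ be $\hat t$ with $e^{1/2}$ applied to the first index. The cross term in $\|e^{1/2}\xi\|^2$ is $2\Re\langle[\KK,\cT]\rangle$, which is the integral on the left. Normal ordering gives
\[
\|e^{1/2}\dd^*\Psi\|^2=96\|g\|_2^2-288\sum_{ijk}\Big\|\sum_l\bar g_{ijkl}\cc_l\Psi\Big\|^2+144\sum_{ij}\Big\|\sum_{kl}\bar g_{ijkl}\cc_l\cc_k\Psi\Big\|^2-\|e^{1/2}\dd\Psi\|^2\,.
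\]
The constant equals $\langle\cT\Omega,\KK\cT\Omega\rangle=\cE_\cS$. The two negative terms form $-\mathcal Q$ and are bounded by Lemma \ref{lem:t}. The remaining term is $\mathcal R$.

To bound $\mathcal R^{1/2}$, insert the integral over $s$, using $e^{1/2}\exp(-se/2)\le s^{-1/2}$ on the first index. If $k,l$ belong to the same pair of $t$, we get at most
\[
\int_0^\infty s^{-1/2}\|e^{-s\Lambda/2}J_\cS^\delta\|\Big(\int_\cS\|b(e^{-s\Lambda}F_f^\delta)\Psi\|^2\,d\nu\Big)^{1/2}ds\prec M^2Z^{-\beta}K^{1/2}\,.
\]
Here we used \eqref{eq:tsmall}, the bound $\|J\|\le Z^C$ for very small $s$, and the proof of \eqref{eq:pair}, which tolerates the damping.

If $k,l$ belong to different pairs, let $E\ge\delta$ be the dyadic size of the larger of their energies. We have to bound the $L^2$ norm of $v(x,y)\cc(x)\cc(y)\Psi$, with $v$ as in Lemma \ref{lem:t}. The field operator of lower energy has squared norm at most $\rho_E(x)$, and the other one contributes $CK/E$. Moreover, $\int v^2\rho_E\,dx\prec M^2Z^{1/3}E+r_1E^{3/2}$. The integral over $s$ gives a factor $CE^{-1/2}$. Summing over $E$, we get $\prec M^2Z^{-1/3}K^{1/2}$.
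\end{proof}

We also need the commutator of $\cT$ with a pair operator. Contracting both indices of $G$ with one pair of $t$ gives $b^*(t\bar G)$. Every other contraction uses a mixed splitting. Hence
\begin{equation}\label{eq:contract}
\big\|\big([b(G),\cT]-b^*(t\bar G)\big)\Phi\big\|\prec M^2Z^{-1/3}\|G\|_2\|(\cN_\tau+1)^2\Phi\|\,,\qquad\|t\bar G\|\prec M^2Z^{-1/3}\|G\|_2\,,
\end{equation}
whenever $G$ involves only modes of energy above $\tau\le\delta$.

\subsection{Bosonization at Long Range}
\begin{prp}[Lower Bound for the Pair Hamiltonian]\label{prp:bos}
We have
\[
K+\langle\mathcal V\rangle\ge\cE(J^\delta)+\cE_{\rm x}(J^\delta)-Z^{-c}(K+Z)\,.
\]
The same holds with $\nu$ replaced by $2\nu$ on both sides.
\end{prp}
\begin{proof}
The factor two affects only constants, so we consider $\nu$. Let $\cS$ be the set of inner bumps, $\tau=Z^{1-20\beta}$ and $\cN=\cN_\tau$. If $K\ge Z^{1+3\beta}$, the claim follows from Lemmas \ref{lem:square} and \ref{lem:J}, so we assume the opposite. By Lemma \ref{lem:J}(a), \eq\eqref{eq:count} and Lemma \ref{lem:modes},
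\begin{equation}\label{eq:trunc}
\|J_\lo-\mathcal PJ_{\cS_0}\|_2^2\lesssim Z^{1-8\beta}\,.
\end{equation}
Put $\mathcal A(\Psi):=\|e_0^{1/2}\xi(\Psi)\|^2+\frac12\int_{\cS_0}\|n(f)\Psi\|^2\,d\nu$. By Lemma \ref{lem:square} and \eqref{eq:split}, it suffices to prove
\begin{equation}\label{eq:goal}
\mathcal A(\Psi)\ge\cE(J_\lo^\tau)+\frac12\|J_\lo\|_2^2-\Re\int_\lo\langle F_f,t\bar F_f\rangle\,d\nu-CZ^{1-c}\,.
\end{equation}
We may assume that $\mathcal A(\Psi)\le Z^{1+3\beta}$.

\paragraph{Localizing the Number of Excitations.}
We have $\langle\cN\rangle\le K/\tau\le Z^{C\beta}$. Let $\theta$ be a smooth cutoff equal to one near zero, and let $\Phi:=\theta(\cN/N_1)\Psi$. The operators $\cc$ and $\dd^*$ shift $\cN$ by at most three. The parts of $n(f)$ that change $\cN$ shift it by at most two, and are bounded by $C(\|F_f\|_2+\|f\Pi_\tau\|_2)(\cN+1)^{1/2}$. Commuting $\theta$ through these operators gives
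\[
\mathcal A(\Phi)^{1/2}\le\mathcal A(\Psi)^{1/2}+Z^{1/2+C\beta}/N_1\,,\qquad\|\Phi\|^2\ge1-Z^{C\beta}/N_1\,.
\]
Take $N_1=Z^{C'\beta}$ with $C'$ large. It is then enough to prove \eqref{eq:goal} for unit vectors $\Phi$ supported in $\cN\le Z^{C\beta}$.

\paragraph{Kinetic Energy.}
Let $Y_\alpha:=([\cc_i,b^*(G_\alpha)])_i$. Since $G_\alpha$ lies in one block, the anticommutation relations give
\[
Y_\alpha^*e_0\cc=\lambda_\alpha b(G_\alpha)\,,\qquad Y_\alpha^*e_0Y_{\alpha'}=\lambda_\alpha\delta_{\alpha\alpha'}+O(Z^{1/3+C\beta}\cN)\,.
\]
Similarly, $\lambda_\alpha^{-1}Y_\alpha^*e_0\dd^*$ equals $b^*(t\bar G_\alpha)$, with the same error bound as in \eqref{eq:contract}. We apply Bessel's inequality to the almost orthonormal family $\lambda_\alpha^{-1/2}e_0^{1/2}Y_\alpha$ and obtain
\[
\|e_0^{1/2}\xi(\Phi)\|^2\ge\sum_\alpha\lambda_\alpha\|\tilde b_\alpha\Phi\|^2-Z^{2/3+C\beta}\,,\qquad\tilde b_\alpha:=b(G_\alpha)+b^*(t\bar G_\alpha)\,.
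\]

\paragraph{Commutators.}
Put $\tilde F_f:=\mathcal P(F_f-t\bar F_f)$ for $f\in\cS_0$, and let $\tilde J$ be the associated map. By \eqref{eq:ccr} and the symmetry of $t$, the expectations in $\Phi$ satisfy
\begin{align*}
\langle[\tilde b_\alpha,\tilde b_{\alpha'}^*]\rangle&=\delta_{\alpha\alpha'}-\langle t\bar G_{\alpha'},t\bar G_\alpha\rangle+O(Z^{-2/3+C\beta})\,,\qquad\langle[\tilde b_\alpha,\tilde b_{\alpha'}]\rangle=O(Z^{-2/3+C\beta})\,,\\
\langle[\tilde b_\alpha,n(f)]\rangle&=\langle G_\alpha,\tilde F_f\rangle+O(Z^{1/6+C\beta})\,.
\end{align*}
For the second line, note that $G=G_\alpha$ and $G=t\bar G_\alpha$ have rank at most $Z$. By \eqref{eq:Gamma}, therefore, $|\tr[G,f](\gamma-P)|\le2Z^{1/2}\|G\|\langle\cN\rangle^{1/2}$. Lemma \ref{lem:boson}(b) now gives
\[
\mathcal A(\Phi)\ge\cE^0(\tilde J)+\tfrac12\|\tilde J\|_2^2-\tfrac12\big\|\big(\Im\langle\tilde F_f,\tilde F_{f'}\rangle\big)\big\|_1-Z^{5/6+C\beta}\,.
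\]
The first term is $\cE(J_\lo^\tau)+O(Z^{1-c})$. This follows from \eqref{eq:E0}, \eqref{eq:lip} and \eqref{eq:tsmall}, because $\Lambda\ge\delta$ on the vectors $\mathcal Pt\bar F_f$. In the other two terms we remove $\mathcal P$ from $F_f$ by \eqref{eq:trunc}, and we drop the part quadratic in $t$ by \eqref{eq:tsmall}. The second term then gives the remaining terms in \eqref{eq:goal}. The third vanishes. Indeed, $2i\Im\langle F_f,F_{f'}\rangle=\tr P[f,f']=0$, and $\langle F_f,t\bar F_{f'}\rangle+\langle t\bar F_f,F_{f'}\rangle$ is real by symmetry.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:rpa}]
Suppose that $\langle H_Z\rangle\le E_Z^{\rm HF}$. Proposition \ref{prp:red} gives $K+\langle\mathcal V\rangle\le Z^{-c}(K+Z)$. Proposition \ref{prp:bos} for $2\nu$ gives $K+2\langle\mathcal V\rangle\ge-CZ\log Z-Z^{-c}K$. Hence $K\lesssim Z\log Z$. Inserting this in the two propositions proves the lower bound.
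\end{proof}

\section{The Trial State and its Energy}\label{sec:trial}
Now let $\tau=\delta$ and $\cN=\cN_\delta$, and let $\cS$ be the set of all short bumps. We abbreviate $b_f:=b(F_f^\delta)$.

\subsection{Transferring the Bosonic Ground State}
\begin{lem}[Collective State]\label{lem:Xi}
There is a unit vector $\Xi$, a polynomial of degree at most $M^3$ in the $b^*(G_\alpha)$ applied to $\Omega$, such that $\langle\Xi,\KK\Xi\rangle\prec Z$ and
\[
\langle\Xi,\KK\Xi\rangle+\int_\lo\big(\|b_f\Xi\|^2+\Re\langle\Xi,b_f^2\Xi\rangle\big)\,d\nu=\cE(J_\lo^\delta)+O(Z^{1-c})\,.
\]
\end{lem}
\begin{proof}
Let $\Xi_0$ be the bosonic ground state from Lemma \ref{lem:boson}(a) for $\mathcal PJ_{\cS_0}$. Comparison with $2\nu$, as above, shows that its kinetic energy is $\prec Z$. So its mean boson number is $\prec M^2$. In a quasi-free state, the $j$-th moment of the boson number is at most $C_j(1+\text{mean})^j$. We can therefore truncate $\Xi_0$ at $M^3$ bosons, with errors smaller than every power of $Z$.

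Let $\iota$ map a polynomial in the bosonic creation operators, applied to the vacuum, to the same polynomial in the $b^*(G_\alpha)$ applied to $\Omega$. This map intertwines the creation operators, and also the kinetic energies defined by $\Lambda_0$ and $e_0$. On the $n$-boson sector, $\iota^*\iota$ is the compression of $\sum_\pi\operatorname{sgn}(\pi)U_\pi$, where $U_\pi$ permutes the hole indices.

Let $\epsilon:=\max\|G_\alpha\|$. In a matrix element of $U_\pi$, a cycle of length $l\ge2$ gives the trace of a product of $2l$ operators $G_\alpha$ and $G_\alpha^*$. This trace is at most $\epsilon^{2l-2}\le\epsilon^l$ in modulus. A permutation moving $j$ points thus has compression of norm at most $(\epsilon\dim\cH_0)^j$. There are at most $n^j$ such permutations. Hence $\|\iota^*\iota-1\|\le Z^{-2/3+C\beta}$ for $n\le M^3+2$.

Let $\Xi$ be $\iota\Xi_0$, normalized. The expectations of the kinetic energy, of $b^*b^*$ and of $bb^*$ agree with the bosonic ones, with a total energy error $Z^{1/3+C\beta}$. The terms $b^*b$ follow from \eqref{eq:ccr}. We conclude by $e_0\le e\le(1+Z^{-\beta})e_0$ on the occupied modes, Lemmas \ref{lem:modes} and \ref{lem:J}(a), and \eqref{eq:E0}.
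\end{proof}

Our trial state is
\[
\Psi:=(1-\cT)\Xi\,.
\]
It has $Z$ electrons and $O(M^3)$ excitations, all of energy above $\delta$. On such states, $\cT$ has norm at most $M^CZ^{-\beta/2}$ by \eqref{eq:tsmall}, and $e^{1/2}\dd^*$ has norm at most $M^CZ^{1/2}$. In particular, $\|\Psi\|=1+O(M^CZ^{-\beta/2})$ and $\langle\Psi,\KK\Psi\rangle\le M^CZ$.

\subsection{Expectation Value of the Hamiltonian}
Let $\mathcal D_f:=n(QfQ+PfP)$. In the expectation in $\Psi$, we can replace $W_f$ by
\[
b_f^{*2}+b_f^2+2b_f^*b_f+2(b_f^*\mathcal D_f+\mathcal D_fb_f)+{:}\mathcal D_f^2{:}\,.
\]
We will use the bound $\|b(G)\Phi\|\lesssim\|\Lambda^{-1/2}G\|_2\|(\KK\cN)^{1/2}\Phi\|$. We will also use, for any set $\cS'$ of bumps,
\begin{equation}\label{eq:rel}
\int_{\cS'}\|b_f\Phi\|^2\,d\nu\lesssim\|\Lambda^{-1/2}J_{\cS'}^\delta\|^2\langle\Phi,\KK\cN\Phi\rangle\,.
\end{equation}
Both follow by summing a one-pair inequality over all pairs of excitations.

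\paragraph{Negligible Terms.}
The integral of ${:}\mathcal D_f^2{:}$ is bounded by the Coulomb repulsion among the excitations. Since $|x-y|^{-1}\lesssim Z^{-2/3}H_0+Z^{2/3}$, its expectation is at most $M^CZ^{2/3}$ by Proposition \ref{prp:local}(a). The integral of the cubic term has the form $\int\pm\langle b(G_y)\cc(y)\Psi,\cc(y)\Psi\rangle\,dy$, with $G_y=\int f(y)F_f^\delta\,d\nu$. By \eqref{eq:varrho}, $\|\Lambda^{-1/2}G_y\|_2\prec MZ^{1/6}$. So this term is also $O(M^CZ^{2/3})$. Finally, $\int_\cS\|b_f\Psi\|^2d\nu\le M^CZ^{1-\beta}$ by \eqref{eq:rel}.

\paragraph{Kinetic Energy and Short Bumps.}
We have $\xi(\Psi)=(1-\cT)\cc\,\Xi-\dd^*\cT\Xi$. Lemma \ref{lem:square}, with $\mathcal R\ge0$, gives
\[
\langle\Psi,\KK\Psi\rangle+\Re\int_\cS\langle\Psi,b_f^2\Psi\rangle\,d\nu\le\langle\Xi,\KK\Xi\rangle-\cE_\cS+O(Z^{1-c})\,.
\]

\paragraph{Long Bumps.}
By \eqref{eq:contract} and \eqref{eq:ccr},
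\begin{align*}
b_f\Psi&=(1-\cT)b_f\Xi-b^*(t\bar F_f)\Xi+O(M^CZ^{-1/3}\|F_f\|_2)\,,\\
b_f^2\Psi&=(1-\cT)b_f^2\Xi-2b^*(t\bar F_f)b_f\Xi-\langle F_f,t\bar F_f\rangle\Xi+O(M^CZ^{-1/3}\|F_f\|_2^2)\,.
\end{align*}
By \eqref{eq:rel}, $\int_\lo\|b_f\Xi\|^2d\nu\le M^CZ$. Cauchy--Schwarz with the weight $\Lambda\otimes1+1\otimes\Lambda$ gives
\[
\Big\|\int_\lo b_f^2\,d\nu\,\Xi\Big\|\le M^C\cE_2(J_\lo^\delta)^{1/2}\langle\Xi,\KK\Xi\rangle^{1/2}\le M^CZ\,.
\]
Together with \eqref{eq:tsmall}, this shows that $\int_\lo(\|b_f\Psi\|^2+\Re\langle\Psi,b_f^2\Psi\rangle)\,d\nu$ equals the same expression for $\Xi$, minus $\Re\int_\lo\langle F_f,t\bar F_f\rangle\,d\nu$, up to $O(Z^{1-c})$.

Adding the three contributions and using Lemma \ref{lem:Xi} and \eqref{eq:split}, we obtain the upper bound. This completes the proof of Theorem \ref{thm:rpa}.\qed

\section{Evaluating the Effective Energy}\label{sec:eval}
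\subsection{Semiclassical Commutators}
We use two rescalings.
\begin{itemize}
\item In the \emph{global} one, $x=Ly$, $\hbar=L$, $\sH=h/Z$ and $p=|\xi|^2/2-U(y)$. We put $\eta=L$.
\item In the \emph{frozen} one, we fix $z$ and $1\le u\le Z^{1/3}$. Then $x=z+Ly/u$, $\hbar=uL$, $\sH=h/(uZ)$ and $p=|\xi|^2/2-U(z/L)$. We put $\eta=\hbar+1/u$.
\end{itemize}
In both cases $\hbar\sH=-\hbar^2\Delta/2-U_Z-Z^{-4/3}X$, where $U_Z:=Z^{-4/3}(\varphi+\mu)$. The objects $\Sigma$ and $\cL$ refer to the respective $p$.

Let $T\ge2$ be a parameter. A function or symbol is \emph{tame} if each of its derivatives is bounded by a power of $T$. We also require its $y$-support to lie in $|y|\le T^C$ and in $T^{-C}\le|x|/L\le T^C$. A quantity is \emph{small} if it is $O(T^C\eta^c)$ with an absolute $c>0$. We always take $T\le\eta^{-c'}$, with $c'$ chosen last. Small quantities are then below any prescribed power of $1/T$. By \eqref{eq:sol} and \eqref{eq:grad} below, $U_Z$ differs from the potential in $p$ by a small amount in $C^1$ on such supports.

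Fix a normalized radial $\phi\in C_c^\infty(B(0,1))$, and let $\phi_{y,\xi}:=\hbar^{-3/4}\phi((\cdot-y)/\sqrt\hbar)e^{i\xi\cdot(\cdot)/\hbar}$. We quantize by
\[
\Op a:=(2\pi\hbar)^{-3}\int a(y,\xi)\,|\phi_{y,\xi}\rangle\langle\phi_{y,\xi}|\,dy\,d\xi\,.
\]
This preserves positivity and is local in $y$. It is the Weyl quantization of $a$ mollified on the scale $\sqrt\hbar$, so the usual symbolic calculus applies \cite[Chapter 4]{Zwo12}. Put $\sg:=(1+\sH^2)^{-1/2}$. By Proposition \ref{prp:local}(b), $\hbar\|\theta\sg\|_2\le T^C$ for tame cutoffs $\theta(y)$.

\begin{lem}[Semiclassical Bounds]\label{lem:sc}
Let $a,a'$ be tame symbols, with $a$ supported in $|\xi|\le T^C$.
\begin{itemize}
\item[(a)] For $R:=[\sH,\Op a]-\Op(\cL a)$, both $\|R\|$ and $\hbar\|R\sg\|_2$ are small.
\item[(b)] The difference $\hbar^3\tr P\Op a-2(2\pi)^{-3}\int_{p<0}a$ is small.
\item[(c)] If $a'$ is supported in $T_1^{-1}\le|x|/L\le T_1$, then $\hbar^2|\tr\sg^2\Op a'|\le C_1T_1^{C_1}\int|a'|\,d\Sigma$ up to a small error. The constant $C_1$ is absolute.
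\end{itemize}
\end{lem}
\begin{proof}
(a) The calculus handles the operator with symbol $p$. The kernel of $\Op a$ decays rapidly in $|y-y'|/\hbar$. Schur's test therefore gives $\|[W,\Op a]\|\le T^C\hbar\sup|\nabla W|$, with the supremum taken near the support of $a$. This handles the difference of the potentials. By Proposition \ref{prp:local}(a), the exchange part of $\sH$, multiplied by a tame cutoff, has operator norm at most $T^CZ^{-1/6}$. Its Hilbert--Schmidt norm is at most $T^CZ^{-1/6}/\hbar$.

(b) The vector $(\hbar\sH-p(y,\xi))\phi_{y,\xi}$ is small. By the spectral theorem, so is $\|P\phi_{y,\xi}\|^2-1_{p<0}$, outside a set of small measure.

(c) We have $\sg^2\lesssim\sum_EE^{-2}\Pi$, where $\Pi=1(|\sH|\le E)$ and $E\ge1$ is dyadic. The terms with $E>\hbar^{-1/10}$ are small by Proposition \ref{prp:local}(b). For the others let $p_Z:=|\xi|^2/2-U_Z(y)$. Then
\[
\big(-\hbar^2\Delta/2-U_Z-p_Z(y,\xi)\big)\phi_{y,\xi}=\sqrt\hbar\,(\xi\cdot\psi_1+\psi_2)\,e^{i\xi\cdot(\cdot)/\hbar}\,.
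\]
The functions $\psi_j$ do not depend on $\xi$. They are supported in $B(y,\sqrt\hbar)$ and have norm $O(T_1^C)$. Pair this identity with an orthonormal basis of $\operatorname{Ran}\Pi$. Plancherel's theorem in $\xi$ shows that the region $|p_Z|\ge\hbar^{1/4}(1+|\xi|)$ gives a small contribution. On its complement, $|\xi|\lesssim T_1$. Proposition \ref{prp:local}(c) gives $\|\Pi1_{B(y,\sqrt\hbar)}\|^2\lesssim T_1^CE\sqrt\hbar$. Applying this both to $\phi_{y,\xi}$ and to the identity above, we get
\[
\|\Pi\phi_{y,\xi}\|^2\lesssim T_1^CE\sqrt\hbar\,(1+p_Z^2/\hbar)^{-1}\,.
\]
Integration against $|a'|$ proves (c).
\end{proof}

In the bosonic picture, the commutator of two pair operators is a flux through the Fermi surface. The next lemma is the form that this statement takes here.

\begin{lem}[Classical Response]\label{lem:kubo}
Fix $\omega\ne0$, and define $\chi_\omega$ with $\sH$ in place of $h$. Let $f$ be a real tame function. Let $a$ be as in Lemma \ref{lem:sc}, and put $a':=(\cL-i\omega)a-f$. Let $F$ be real and bounded, with tame derivatives near the support of $a$, and let $\hbar\|QFP\|_2\le T_2\le T^C$. Then, up to a small error,
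\[
\Big|\hbar^2\chi_\omega(F,f)-\int F\,\cL a\,d\Sigma\Big|\le C_\omega T_2\big(\hbar^2\tr\sg^2\Op|a'|^2\big)^{1/2}.
\]
\end{lem}
\begin{proof}
We have $\chi_\omega(F,f)=\tr P[F,G]$ whenever $[\sH,G]-i\omega G=f$. This trace involves only $QGP$ and $PGQ$. The operator $A=\Op a$ solves the same equation with the error $\Op a'$ and a remainder as in Lemma \ref{lem:sc}(a). For any operator $R$ we have $\|(\Lambda\pm i\omega)^{-1}QRP\|_2\le C_\omega\|R\sg\|_2$. So replacing $G$ by $A$ costs the stated error.

Next, $[F,A]=i\hbar\Op(\nabla F\cdot\nabla_\xi a)$ up to an operator of trace norm at most $T^C\hbar^{-3/2}$. Apply Lemma \ref{lem:sc}(b), and integrate by parts in $\xi$. This gives $i\int\{p,F\}\,a\,d\Sigma$, which equals $\int F\,\cL a\,d\Sigma$.
\end{proof}

\subsection{The Three Frequency Regimes}
We return to atomic units. In the next proposition, $\chi_\omega$ is associated with the full $J$.

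\begin{prp}[Limits of the Response]\label{prp:limits}\
\begin{itemize}
\item[(a)] For fixed $u>0$, we have $-(2\pi)^{-1}\log\det_2(1+\chi_{uZ})\to g_{\rm cl}(u)$.
\item[(b)] For $1\le u\le Z^{1/3}$, we have $(4\pi)^{-1}\tr\chi_{uZ}^2=3\Ac u^{-1}\big(1+O(u^{-c}+(uL)^c)\big)$.
\item[(c)] For fixed $s>0$, we have $Z^{1/3}(4\pi)^{-1}\tr\chi_{sZ^{4/3}}^2\to\int\rho^{\rm TF}\kF^{-2}g_{\rm hom}(s/\kF^2)$.
\item[(d)] We have $\cE_{\rm x}(J^\delta)/Z\to e_{\rm x}$.
\end{itemize}
\end{prp}
\begin{proof}
By Lemma \ref{lem:J}(b), restricting $\chi_\omega$ to $\cS_T(\omega)$ changes it by $O(T^{-1/32}\mathfrak m(\omega))$ in Hilbert--Schmidt norm. For fixed $\omega/Z<1$ we use $\cS_T(Z)$ and lose a constant. We make this restriction throughout.

(a) Use the global rescaling. The bumps now range over a fixed compact set, and the kernels are uniformly bounded. It suffices to show that $\hbar^2\chi_u(f',f)\to\langle f',\chi_u^{\rm cl}f\rangle$ pointwise. Cutting $f$ and $f'$ off in $|y|\le\epsilon$ changes both sides by $o(1)$ as $\epsilon\to0$, by Proposition \ref{prp:local}(d). So we may assume that they vanish near the origin.

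Let $\theta$ be a smooth function of $p$ and $|y\times\xi|$ that restricts to energies close to zero and removes the angular momenta below $\epsilon'$. The orbits starting in the support of $f\theta$ stay in a compact set away from the origin. For $a:=i\int_0^Se^{-us}(f\theta)\circ\Phi_{-s}\,ds$ we have
\[
a'=-f(1-\theta)-e^{-uS}(f\theta)\circ\Phi_{-S}\,.
\]
Use Lemma \ref{lem:kubo}, and apply Lemma \ref{lem:sc}(c) to the two terms separately. Let first $Z\to\infty$, then $S\to\infty$, and then $\epsilon'\to0$. The limit is $\langle f',\cL(\cL-iu)^{-1}f\rangle_{L^2(\Sigma)}$. By time reversal, this is $\langle f',\chi_u^{\rm cl}f\rangle$. The operator on $L^2(\nu)$ with this kernel has the same non-zero spectrum as $Y_u$. It is Hilbert--Schmidt by Fatou's lemma. Since $\det_2$ is continuous in Hilbert--Schmidt norm, (a) follows.

(b) We may assume that $\eta$ is sufficiently small, and take $T=\eta^{-c'}$. For $f\in\cS_T(uZ)$ use the frozen rescaling at its center. The frequency becomes $\pm1$. For the upper sign take $a:=i\theta(\xi)\int_0^Te^{-s}f(y-s\xi)\,ds$, where $\theta$ is a tame cutoff equal to one near $p=0$. Then $a'=O(e^{-T})$ on $p=0$. The lower sign is symmetric.

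Apply Lemma \ref{lem:kubo} to $F=\int\zeta f'\,d\nu$, with $\zeta$ normalized in the rescaled space $L^2(\cS_T)$. The hypothesis on $F$ holds uniformly in $\zeta$, by the bound on $\|J_{\mathcal C}\|$ in the proof of Lemma \ref{lem:J}. Thus, up to a small error in $L^2$ as a function of $f'$, the kernel $\hbar^2\chi_{\pm1}(f',f)$ is that of the Fourier multiplier
\[
\int\frac{\xi\cdot q}{\xi\cdot q\mp i}\,\frac{2\delta(p)\,d\xi}{(2\pi)^3}=\frac{\kF}{\pi^2}\,\mathsf R\Big(\frac1{\kF|q|}\Big)\,,\qquad\mathsf R(s):=1-s\arctan\frac1s\,,
\]
where $\kF=\kF(z/L)$. This kernel decays exponentially on the scale $T^C$, so boundary effects in $z$ are small. Integrate its square over $f$ and $f'$, and remove the cutoffs with relative error $O(T^{-c})$. For $\tr\chi_{uZ}^2$ we obtain
\[
\frac1u\int dy\int\frac{dq}{(2\pi)^3}\Big(\frac{4\kF}{\pi|q|^2}\,\mathsf R\Big(\frac1{\kF|q|}\Big)\Big)^2=\frac8{\pi^4u}\int\kF^3\int_0^\infty\mathsf R^2=\frac{12\pi\Ac}u\,.
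\]
Here we used $\int\kF^3=3\pi^2$ and the classical value $\int_0^\infty\mathsf R^2=\pi(1-\log2)/3$.

(c) Fix $y\ne0$, and magnify by $Z^{2/3}$ around $z=Ly$. On smooth compactly supported functions, $Z^{-4/3}h$ converges to $-\Delta/2-U(y)$. It therefore converges in the strong resolvent sense. Let $f$ be a fixed bump in these coordinates. By \eqref{eq:cacc} below, summed over the orbitals, $\|\nabla fP\|_2$ is bounded. Moreover, $\theta(-i\nabla)f$ is Hilbert--Schmidt for every compactly supported cutoff $\theta$. Hence $F_f$, $(\Lambda\pm is)^{-1}F_f$ and $e^{-s\Lambda}F_f^\delta$ converge in Hilbert--Schmidt norm to their counterparts for the free gas with Fermi momentum $\kF(y)$.

For $G\in\cH$ we have $|\langle F_{f'},G\rangle|\le\|f'P\|_2\|1_{B_{f'}}G\|_2$. So the convergence of the kernel holds in $L^2$ as a function of $f'$. Integrate over $f$ by dominated convergence, and let $T\to\infty$. The limit is the integral over $y$ of the homogeneous expression, which is the one stated.

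(d) Write $\cE_{\rm x}=\frac12\int_0^\infty\langle w_s,\mathcal Xw_s\rangle\,ds$, where $w_s:=\int G_f\otimes G_f\,d\nu$ and $G_f:=e^{-s\Lambda/2}F_f^\delta$. Let $\omega=1/s\ge Z$. Then $\|w_s\|\lesssim\omega\,\mathfrak m(\omega)$. So the integral over $s\le\epsilon Z^{-4/3}$ is $O(\epsilon^{1/8}Z)$.

For $Z\le\omega\le Z^{4/3}$, restricting to $\cS_T(\omega)$ costs $O(T^{-1/16}Z\omega)$. After the restriction we use $|\tr(G^*G')^2|\le\tr G^*G\,G'^*G'$ and get
\[
|\langle w_s,\mathcal Xw_s\rangle|\le\Big\|\int G_f^*G_f\,d\nu\Big\|_2^2\lesssim r_{\min}^{-2}\tr\big(1_{|x|\le TL}Pe^{-s|h|}\big)\lesssim T^3(\omega/Z^{4/3})^2Z\omega\,,
\]
where $r_{\min}=Z^{2/3}/(T\omega)$. Choosing $T=(sZ^{4/3})^{1/4}$ bounds the integrand by $C(Z/s)(sZ^{4/3})^{-1/64}$. For $s>1/Z$, the bounds at $s=1/Z$ persist with the extra factor $e^{-\delta(s-1/Z)}$. So the integral over $s\ge Z^{-4/3}/\epsilon$ is $O(\epsilon^{1/64}Z)+o(Z)$.

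In the remaining range, restrict to $\cS_T(\omega)$ with $T$ fixed and magnify as in (c). The integral over $f'$ is a bounded quadratic form in the kernel of $e^{-s\Lambda}F_f^\delta$, because the truncated potential is bounded. It therefore converges to its homogeneous value. Removing the cutoffs gives $e_{\rm x}\int\rho^{\rm TF}=e_{\rm x}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $g_Z(u):=-(2\pi)^{-1}\log\det_2(1+\chi_{uZ})$, with $\chi$ now associated with $J^\delta$. Since $\chi_{-\omega}$ is the transpose of $\chi_\omega$, we have $\cE(J^\delta)=-Z\int_0^\infty g_Z$. Split the integral at $u=Z^{1/6}$, and substitute $u=Z^{1/3}s$ in the upper part. This gives
\begin{align*}
-\frac{\cE(J^\delta)}Z-\Ac\log Z={}&\int_0^{Z^{1/6}}\Big(g_Z(u)-\frac{3\Ac}u1_{u>1}\Big)du\\
&+\int_{Z^{-1/6}}^\infty\Big(Z^{1/3}g_Z(Z^{1/3}s)-\frac{3\Ac}s1_{s<1}\Big)ds\,.
\end{align*}
For $u\le1$ we have $|g_Z(u)|\lesssim\log^4(2/u)$ by Lemma \ref{lem:J}(c). On any range $u\ge\epsilon$, Lemma \ref{lem:J}(b) lets us replace $J^\delta$ by $J$, with total error $o(1)$. For $u\ge1$ we have $g_Z(u)=(4\pi)^{-1}\tr\chi_{uZ}^2+O(u^{-3/2})$.

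Proposition \ref{prp:limits}(b) now provides integrable majorants for $u\ge1$ and $s\le1$. For $s\ge1$, Lemma \ref{lem:J}(b) provides the majorant $Cs^{-9/8}$. By Proposition \ref{prp:limits}(a),(c), the right side converges to
\[
\int_0^\infty\Big(g_{\rm cl}(u)-\frac{3\Ac}u1_{u>1}\Big)du+\int dy\,\rho^{\rm TF}\int_0^\infty\Big(\kF^{-2}g_{\rm hom}(s/\kF^2)-\frac{3\Ac}s1_{s<1}\Big)ds\,.
\]
The standard expansion of the Lindhard function at small $q$ gives $g_{\rm hom}(s)=3\Ac/s+O(s^{c-1})$ as $s\to0$. Rescaling $s$ in the inner integral produces the term $3\Ac\log\kF^2$. Together with Proposition \ref{prp:limits}(d) and Theorem \ref{thm:rpa}, this proves Theorem \ref{thm:main}.\qed

\section{Counting States near the Fermi Level}\label{sec:count}
\subsection{Proof of Proposition \ref{prp:local}}
Solovej \cite[Theorem 1.4]{Sol03} proved that, for every Hartree--Fock minimizer of a neutral atom and some universal $\epsilon_0>0$,
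\begin{equation}\label{eq:sol}
|\varphi(x)-Z^{4/3}U(x/L)|\lesssim|x|^{-4+\epsilon_0}+1\,.
\end{equation}
Recall that $U(y)$ is comparable to $\min\{|y|^{-1},|y|^{-4}\}$ \cite{LS77a}. The Lieb--Thirring inequality gives $\int\rho^{5/3}\lesssim Z^{7/3}$, and hence $X\le\rho*|x|^{-1}\lesssim Z^{4/3}$. So $|\varphi|\lesssim k^2$ for $|x|\ge1/(2Z)$. By Newton's theorem, the spherical average of $\varphi$ at radius $R$ is at least $(2R)^{-1}\int_{|x|>2R}\rho$. This gives the bound on the exterior charge.

\paragraph{Densities.}
Let $\kappa\ge k(z)$, and let $\Pi:=1(h+\mu\le\kappa^2)$. If $|z|\le2/Z$, then $\|H_0\Pi\|\lesssim\kappa^2$, so the density of $\Pi$ is $O(\kappa^3)$ by Sobolev's inequality. Otherwise, let $\theta$ be a cutoff to $B(z,1/(4\kappa))$ that equals one on the ball of half this radius. With $S:=(\kappa^2-h-\mu)\Pi\ge0$,
\[
\theta\Pi=\int_0^\infty e^{-s(H_0+\kappa^2)}\big(\theta(2\kappa^2+\varphi+X)+[H_0,\theta]\big)\Pi e^{-sS}\,ds\,.
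\]
Evaluate this at $z$, and move the derivative in $[H_0,\theta]$ onto the heat kernel. The heat kernel has $L^2$ norm $Cs^{-3/4}$, and so does its gradient multiplied by $|x-z|$. Hence the density of $\Pi$ at $z$ is at most
\begin{equation}\label{eq:dens}
C\kappa^3(1+\kappa^{-2}\|\theta X\|)^2\,.
\end{equation}
Furthermore, since $|P(x,y)|^2\le\rho(x)\rho(y)$, the density of $X^2$ satisfies
\begin{equation}\label{eq:X2}
\int\frac{|P(x,y)|^2}{|x-y|^2}\,dy\le\rho(x)\Big(16\kappa^2+\int_{|x-y|\le1/(4\kappa)}\frac{\rho(y)\,dy}{|x-y|^2}\Big)\,.
\end{equation}
The orbitals are bounded, so $m:=\sup\rho/k^3$ is finite. Suppose that $m>a^{12}$ for a large constant $a$. Choose $z$ with $\rho(z)\ge mk(z)^3/2$, and take $\kappa=m^{1/3}k(z)/a$. Then \eqref{eq:X2} gives $\|\theta X\|_2\lesssim a^3\kappa\le\kappa^2$. By \eqref{eq:dens}, $\rho(z)\le Cmk(z)^3/a^3$, a contradiction. Thus $\rho\lesssim k^3$. The bounds on the densities of $X^2$ and $\Pi_E$ follow from \eqref{eq:X2} and \eqref{eq:dens}. Also,
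\[
X=\int fPf\,d\nu\le\int\min\{1,\tr fP\}\,f\,d\nu\lesssim k\,.
\]

If we use $P$ in place of $\Pi$, then $S\ge|\mu|$ on its range. The argument then gives $\rho\lesssim k^4|\mu|^{-1/2}$ for $|z|\ge2/Z$. But \eqref{eq:sol} and $\Delta\varphi=4\pi\rho$ show that a fixed small annulus contains a charge that is bounded below. Hence $|\mu|\lesssim1$.

Let $V:=\varphi+\mu$. The bound on $\rho$, Poisson's equation and \eqref{eq:sol} imply
\begin{equation}\label{eq:grad}
\begin{gathered}
V\gtrsim k^2\quad\text{and}\quad|\nabla V|\lesssim\min\{Z|x|^{-2},|x|^{-5}\}\qquad\text{for }|x|\le8R_*\,,\\
|x\cdot\nabla V+V|\lesssim Z^{4/3}\qquad\text{for }|x|\le4L\,.
\end{gathered}
\end{equation}
Interpolating \eqref{eq:sol} with the bound on the Laplacian gives an estimate in the global rescaling: $U_Z-U=O(T^CZ^{-c})$ in $C^1$ on $1/T\le|y|\le T$.

We will repeatedly use, for real cutoffs $\theta$, the identity
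\begin{equation}\label{eq:cacc}
\tfrac12\|\nabla(\theta u)\|^2=\int V\theta^2|u|^2+\Re\langle\theta^2u,(h+X)u\rangle+\tfrac12\|u\nabla\theta\|^2\,.
\end{equation}
In the next two paragraphs, $u$ is a unit vector in $\operatorname{Ran}\Pi_E$.

\paragraph{Virial Bound.}
Let $Z\le E\le Z^2$ and $R:=Z^{1/3}E^{-2/3}$. Let $w=\theta u$, where $\theta$ cuts off between $|x|=R$ and $|x|=2R$. By \eqref{eq:cacc} on the annulus, $\|(H_0-V)w\|\lesssim E$. The virial identity reads
\[
\langle w,H_0w\rangle=2\Re\langle(H_0-V)w,(x\cdot\nabla+1)w\rangle-\int(x\cdot\nabla V+V)|w|^2\,.
\]
It gives $\|\nabla w\|^2\lesssim(ER)^2=Z/R$. Consequently,
\begin{equation}\label{eq:virial}
\int\frac Z{|x|}|u|^2\lesssim(ZE)^{2/3}\qquad\text{for }E\ge Z\,.
\end{equation}
For $E\ge Z^2$ this follows directly from Hardy's inequality. Dyadic summation gives $Z/|x|\lesssim Z^{1/3}(|h|+Z)$, which completes the proof of (a).

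\paragraph{Morawetz Bound.}
Let $|z|\le4R_*$ and $E_*(z)\le E\lesssim k^2$, where $k=k(z)$. Put $\ell:=\frac18\min\{|z|+1/Z,L\}$, so that $k\ell\gtrsim1$. Let $N$ be the $L^2$ norm of $u$ on $B(z,3\ell)$. On this ball, $(H_0-V)u$ has norm at most $E+C(kZ)^{1/2}\lesssim E$. By \eqref{eq:cacc}, the norm of $\nabla u$ on $B(z,2\ell)$ is $O(kN+E/k)$.

Let $w=\theta u$, where $\theta$ cuts off between the radii $\ell$ and $2\ell$. For $a:=(s^2+|x-z|^2)^{1/2}$ we have
\[
\Re\big\langle(H_0-V)w,(2\nabla a\cdot\nabla+\Delta a)w\big\rangle=\int\nabla^2a(\nabla\bar w,\nabla w)-\frac14\int\Delta^2a\,|w|^2+\int\nabla a\cdot\nabla V|w|^2\,.
\]
Here $\nabla^2a\ge s^2/a^3$ and $-\Delta^2a=15s^4/a^7$. We use Hardy's inequality for $(\Delta a)w$, and also for $\nabla V$ if $|z|\le2/Z$. For $s\le\ell$ we obtain
\begin{equation}\label{eq:mor}
s^{-1}\int_{B(z,s)}|\nabla u|^2+s^{-3}\int_{B(z,s)}|u|^2\lesssim k^2N^2/\ell+kE\lesssim D(z)E\,.
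\end{equation}
The last step uses $N\le1$ if $|z|\ge L$, and \eqref{eq:virial} otherwise. Letting $s\to0$ and taking the supremum over $u$ proves (b) for $E\le k^2$. For larger $E$, (b) follows from (a).

Statement (c) follows from (b) if $k_fr\lesssim1$. For $1/k_f\le r\le\ell/2$, use $V\gtrsim k^2$ in \eqref{eq:cacc}, and bound the gradient by \eqref{eq:mor} with $s=2r$. For $r>\ell/2$ the claim is trivial if $|z|\ge L$, and it follows from \eqref{eq:virial} otherwise.

\paragraph{Variance.}
If $k_fr<1$, then (d) follows from $\rho\lesssim k^3$. Otherwise let $E\ge E_f$ and $g:=P(|h|+E)^{-1}$. Since $\Lambda F_f=Q[h,f]P$,
\[
\|1(\Lambda>E)F_f\|_2\le2\|[h,f]g\|_2\,.
\]
By (b), the density of $g^2$ is $O(D/E)$ on $B(z,2r)$. Sum \eqref{eq:cacc} over the orbitals with the weights $g^2$, using that $h\le0$ on them. This gives $\|1_{B_f}\nabla g\|_2^2\lesssim k_f^2r^3D_f/E$. Moreover, $\|[X,f]g\|_2^2\lesssim k_f^5r^3/E^2$. Since $k_fr^3\lesssim1$, both contributions are $O(r^3D_fE_f^2/E)$. Taking $E=E_f$ and adding $\tr f^2P\Pi_{E_f}$ gives the bound on $\|F_f\|_2^2$.\qed

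\subsection{Proof of Proposition \ref{prp:nondeg}}
We use the global rescaling with $T=Z^d$. Note that Lemma \ref{lem:sc} relies only on the preceding subsection.

\paragraph{The Classical Flow.}
The function $\mathsf u(r):=2r^2U(r)$ has a single critical point, a maximum of height $\ell_c^2$; see \cite{FS93}. This maximum is non-degenerate, since the Thomas--Fermi equation gives $\mathsf u'''>0$ wherever $\mathsf u'=\mathsf u''=0$. Also, $r\mathsf u'/\mathsf u$ tends to $1$ at zero and to $-2$ at infinity. The main theorem of Fefferman and Seco \cite{FS93}, whose proof is computer assisted, implies that
\[
|\mathsf F''(\ell)|\ge c>0\quad\text{on }(0,\ell_c)\,,\qquad\text{where }\mathsf F(\ell):=\int_0^\infty(\mathsf u(r)-\ell^2)_+^{1/2}\,\frac{dr}r\,.
\]
A zero energy orbit with angular momentum $\ell$ is periodic in $r$, with period bounded below. During one period it rotates by the angle $\alpha(\ell):=-2\mathsf F'(\ell)$, which is a bounded function of $\ell$.

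Fix a large integer $N$. Call a point of $\{p=0\}$ \emph{good} if
\[
T^{-N}\le\ell\le\ell_c-T^{-N}\,,\qquad\operatorname{dist}(j\alpha(\ell),2\pi\mathbb Z)\ge T^{-N}\quad\text{for }1\le j\le T^2\,.
\]
The other values of $\ell$ have measure $O(T^{2-N})$. So the points with $T^{-6}\le|y|\le2T$ that are not good have Liouville measure $O(T^{C-N/2})$, with $C$ independent of $N$.

In the rest of the proof, exponents may depend on $N$. Within distance $T^{-C}$ of a good point, the flow has tame derivatives for $|t|\le2T$. Indeed, one period crosses $O(\log T)$ dyadic shells. After rescaling, each crossing is a flow for bounded time along a vector field with bounded derivatives. Further periods only add rotations. By the implicit function theorem, the period and the angle have tame derivatives in $(p,\ell)$.

Moreover, a good point is moved by at least $T^{-C}$ for $1\le|t|\le2T$. For if $(r,\dot r)$ nearly returns, then $t$ is close to a non-zero multiple $j$ of the period. The point has then been rotated by nearly $j\alpha(\ell)$.

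\paragraph{Counting.}
The right side of the claimed bound is at least $c\hbar^{-2}T^{-9}$. By Proposition \ref{prp:local}(b), the region $|y|\le T^{-5}$ contributes only $O(\hbar^{-2}T^{-10})$ to the left side. Let $\theta$ be a tame cutoff that equals one on the rest of $B$ and is supported in $2B\cap\{|y|\ge T^{-6}\}$.

Take a tame partition of unity $\sum\theta_i^2=1$ on phase space, whose mesh is a sufficiently high power of $1/T$. Put $A_i:=\Op(\theta\theta_i)$ for those $i$ for which the support of $\theta\theta_i$ contains a good point. There are at most $T^C$ of them. The rest of $\theta^2$ vanishes on the good set. If $N$ is large, Lemma \ref{lem:sc}(c) therefore gives
\[
\tr\theta^2\Pi_E\le\sum_i\tr A_i\Pi_EA_i+\hbar^{-2}T^{-10}\,.
\]

Choose a Schwartz function $\psi\ge0$ with $\psi\ge1$ on $[-1,1]$ and with $\hat\psi$ supported in $[-1,1]$. With $\Theta:=Z/E\le T$ we have
\[
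\tr A_i\Pi_EA_i\le\tr A_i\psi(\Theta\sH)\psi(\sH)^2A_i=\frac1{2\pi\Theta}\int\hat\psi(t/\Theta)\tr Y_t\,dt\,,\qquad Y_t:=A_ie^{it\sH}\psi(\sH)^2A_i\,.
\]
Integrate Lemma \ref{lem:sc}(a) along the flow. Since the support of $\theta\theta_i$ does not return to itself, $\|A_ie^{is\sH}A_i\|$ is small for $1\le|s|\le2T$. Hence $\|Y_t\|$ is small for $3\le|t|\le T$.

For a slightly larger cutoff $\theta'$ we can write $A_i\psi(\sH)=\theta'(\sH+i)^{-1}\cdot(\sH+i)A_i\psi(\sH)$. Both factors have Hilbert--Schmidt norm at most $T^C/\hbar$. Therefore
\[
\|Y_t\|_1\le\|Y_t\|^{1/2}\|Y_t\|_{1/2}^{1/2}\le\|Y_t\|^{1/2}\|A_i\psi(\sH)\|_1\le\|Y_t\|^{1/2}T^C\hbar^{-2}\,,
\]
and the times $|t|\ge3$ are negligible if $d$ is small enough. The times $|t|\le3$ give at most
\[
\frac C\Theta\sum_i\|A_i\psi(\sH)\|_2^2\lesssim\frac1\Theta\tr\theta^2\psi(\sH)^2+\hbar^{-2}T^{-10}\lesssim E\int_BD\,,
\]
by Proposition \ref{prp:local}(b).\qed

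\appendix
\section{Quadratic Boson Hamiltonians}
Let $\cH_0$ be finite-dimensional, with an orthonormal basis $G_\alpha$, and let $\Lambda_0G_\alpha=\lambda_\alpha G_\alpha$ with $\lambda_\alpha>0$. Let $J_0:L^2(\nu)\to\cH_0$ be a Hilbert--Schmidt map, given by vectors $F_f^0$. On the bosonic Fock space over $\cH_0$, with $\phi(F):=\mathsf b(F)+\mathsf b^*(F)$, consider
\[
\mathbb H:=\sum_\alpha\lambda_\alpha\mathsf b_\alpha^*\mathsf b_\alpha+\frac12\int\big(\phi(F_f^0)^2-\|F_f^0\|^2\big)\,d\nu\,.
\]
Part (a) below is classical. Part (b) is a matrix form of the uncertainty principle. It shows that the lower bound needs only the expectations of the commutators.

\begin{lem}[Bosonic Ground State Energy]\label{lem:boson}\
\begin{itemize}
\item[(a)] The operator $\mathbb H$ has a quasi-free ground state, with energy $\cE^0(J_0)$.
\item[(b)] Let $\tilde b_\alpha$ be operators and let $N_f$ be commuting self-adjoint operators. Suppose that, in some unit vector $\Phi$,
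\[
\langle[\tilde b_\alpha,\tilde b_{\alpha'}^*]\rangle=\delta_{\alpha\alpha'}-S_{\alpha\alpha'}+\epsilon_{\alpha\alpha'}\,,\quad\langle[\tilde b_\alpha,\tilde b_{\alpha'}]\rangle=\epsilon'_{\alpha\alpha'}\,,\quad\langle[\tilde b_\alpha,N_f]\rangle=\langle G_\alpha,F_f^0\rangle+\epsilon_\alpha(f)\,,
\]
with a matrix $S\ge0$. Then
\begin{align*}
\sum_\alpha\lambda_\alpha\|\tilde b_\alpha\Phi\|^2+\frac12\int\|N_f\Phi\|^2\,d\nu\ge{}&\cE^0(J_0)+\tfrac12\|J_0\|_2^2-\tfrac12\big\|\big(\Im\langle F_f^0,F_{f'}^0\rangle\big)\big\|_1\\
&-C\sum_{\alpha,\alpha'}\sqrt{\lambda_\alpha\lambda_{\alpha'}}\,\big(|\epsilon_{\alpha\alpha'}|+|\epsilon'_{\alpha\alpha'}|\big)-C\sum_\alpha\sqrt{\lambda_\alpha}\,\|\epsilon_\alpha\|_{L^2(\nu)}\,.
\end{align*}
\end{itemize}
\end{lem}
\begin{proof}
(a) Regard $\cH_0$ as a real phase space. Up to a constant, $\mathbb H$ is the quantization of the positive quadratic form with matrix $\mathsf Q=\Lambda_0+2\int F_f^0\,\Re\langle F_f^0,\cdot\rangle\,d\nu$. By Williamson's normal form it is a sum of oscillators, with frequencies $\Omega_j$. So it has a quasi-free ground state, with energy $\frac12\sum_j(\Omega_j-\lambda_j)-\frac12\|J_0\|_2^2$. Taking determinants of real-linear maps,
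\[
\det(1+\chi_\omega)=\frac{\det(\mathsf Q-i\omega)}{\det(\Lambda_0-i\omega)}=\prod_j\frac{\Omega_j^2+\omega^2}{\lambda_j^2+\omega^2}\,.
\]
The integral of the logarithm over $\R$ is $2\pi\sum_j(\Omega_j-\lambda_j)$, and $\int_\R\tr\chi_\omega\,d\omega=2\pi\|J_0\|_2^2$. This proves (a).

(b) Add to each $\tilde b_\alpha$ an annihilation operator on an auxiliary bosonic Fock space, with commutator matrix $S$, and tensor $\Phi$ with the vacuum. This leaves the left side unchanged, so we may assume $S=0$.

Let $(X_i)$ be the family consisting of $\sqrt{\lambda_\alpha}\Re\tilde b_\alpha$, $\sqrt{\lambda_\alpha}\Im\tilde b_\alpha$ and $N_f/\sqrt2$. Let $\mathcal G:=(\langle X_i\Phi,X_j\Phi\rangle)$ be its Gram operator. The left side equals $\tr\mathcal G-\frac12\sum_\alpha\lambda_\alpha\langle[\tilde b_\alpha,\tilde b_\alpha^*]\rangle$. Both $\mathcal G$ and its complex conjugate are non-negative, so
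\[
\tr\mathcal G\ge\tfrac12\|\mathcal G-\bar{\mathcal G}\|_1=\tfrac12\big\|\big(\langle[X_i,X_j]\rangle\big)\big\|_1\,.
\]
For the exact bosonic operators in the ground state of $\mathbb H$, both sides equal $\frac12\sum_j\Omega_j$ by the normal form. The triangle inequality for the trace norm now gives the claim.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Bac92} V. Bach. Error bound for the Hartree--Fock energy of atoms and molecules. \emph{Commun. Math. Phys.} 147 (1992).
\bibitem{BLPS26} N. Benedikter, S. Lill, M. Porta, B. Schlein. Upper bound on the correlation energy of a dense Fermi gas in the thermodynamic limit. arXiv:2610.25262.
\bibitem{BNPSS20} N. Benedikter, P. T. Nam, M. Porta, B. Schlein, R. Seiringer. Optimal upper bound for the correlation energy of a Fermi gas in the mean-field regime. \emph{Commun. Math. Phys.} 374 (2020). arXiv:1809.01902.
\bibitem{BNPSS21} N. Benedikter, P. T. Nam, M. Porta, B. Schlein, R. Seiringer. Correlation energy of a weakly interacting Fermi gas. \emph{Invent. Math.} 225 (2021).
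\bibitem{BPSS23} N. Benedikter, M. Porta, B. Schlein, R. Seiringer. Correlation energy of a weakly interacting Fermi gas with large interaction potential. \emph{Arch. Ration. Mech. Anal.} 247 (2023).
\bibitem{BCGP16} K. Burke, A. Cancio, T. Gould, S. Pittalis. Locality of correlation in density functional theory. \emph{J. Chem. Phys.} 145 (2016). arXiv:1602.08546.
\bibitem{CHN23} M. R. Christiansen, C. Hainzl, P. T. Nam. The Gell-Mann--Brueckner formula for the correlation energy of the electron gas: a rigorous upper bound in the mean-field regime. \emph{Commun. Math. Phys.} 401 (2023).
\bibitem{CHN24} M. R. Christiansen, C. Hainzl, P. T. Nam. The correlation energy of the electron gas in the mean-field regime. arXiv:2405.01386.
\bibitem{Cri23} S. Crisostomo et al. Seven useful questions in density functional theory. \emph{Lett. Math. Phys.} 113 (2023). arXiv:2207.05794.
\bibitem{DG75} J. J. Duistermaat, V. W. Guillemin. The spectrum of positive elliptic operators and periodic bicharacteristics. \emph{Invent. Math.} 29 (1975).
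\bibitem{FdL86} C. Fefferman, R. de la Llave. Relativistic stability of matter I. \emph{Rev. Mat. Iberoam.} 2 (1986).
\bibitem{FS93} C. Fefferman, L. Seco. Aperiodicity of the Hamiltonian flow in the Thomas--Fermi potential. \emph{Rev. Mat. Iberoam.} 9 (1993), 409--551.
\bibitem{FS94} C. Fefferman, L. Seco. On the Dirac and Schwinger corrections to the ground-state energy of an atom. \emph{Adv. Math.} 107 (1994).
\bibitem{GB57} M. Gell-Mann, K. A. Brueckner. Correlation energy of an electron gas at high density. \emph{Phys. Rev.} 106 (1957).
\bibitem{GS94} G. M. Graf, J. P. Solovej. A correlation estimate with applications to quantum systems with Coulomb interactions. \emph{Rev. Math. Phys.} 6 (1994).
\bibitem{HPR20} C. Hainzl, M. Porta, F. Rexze. On the correlation energy of interacting fermionic systems in the mean-field regime. \emph{Commun. Math. Phys.} 374 (2020).
\bibitem{Hug90} W. Hughes. An atomic energy lower bound that agrees with Scott's correction. \emph{Adv. Math.} 79 (1990).
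\bibitem{KR10} H. Kunz, R. Rueedi. Ground state energy of large atoms and quantum dots. arXiv:0910.4459.
\bibitem{LS77a} E. H. Lieb, B. Simon. The Thomas--Fermi theory of atoms, molecules and solids. \emph{Adv. Math.} 23 (1977).
\bibitem{LS77b} E. H. Lieb, B. Simon. The Hartree--Fock theory for Coulomb systems. \emph{Commun. Math. Phys.} 53 (1977).
\bibitem{Mor68} C. S. Morawetz. Time decay for the nonlinear Klein--Gordon equation. \emph{Proc. Roy. Soc. London A} 306 (1968).
\bibitem{OMS66} L. Onsager, L. Mittag, M. J. Stephen. Integrals in the theory of electron correlations. \emph{Ann. Phys. (Leipzig)} 18 (1966).
\bibitem{PV99} B. Perthame, L. Vega. Morrey--Campanato estimates for Helmholtz equations. \emph{J. Funct. Anal.} 164 (1999).
\bibitem{SBFB57} K. Sawada, K. A. Brueckner, N. Fukuda, R. Brout. Correlation energy of an electron gas at high density: plasma oscillations. \emph{Phys. Rev.} 108 (1957).
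\bibitem{SW87} H. Siedentop, R. Weikard. On the leading energy correction for the statistical model of the atom: interacting case. \emph{Commun. Math. Phys.} 112 (1987).
\bibitem{Sol03} J. P. Solovej. The ionization conjecture in Hartree--Fock theory. \emph{Ann. of Math.} 158 (2003).
\bibitem{Zwo12} M. Zworski. \emph{Semiclassical Analysis}. American Mathematical Society, 2012.
\end{thebibliography}

\end{document}
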